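\documentclass[11pt, reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\U}{\mathcal{U}}

\begin{document}
\title{Distinct zeros and simple zeros of Hecke eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F11, 11F25, 11J97.}
\keywords{Hecke eigenforms, distinct zeros, simple zeros, Wronskians, complex multiplication}
\maketitle

\section{Introduction}

Throughout, $f$ is a nonzero holomorphic modular form of integral weight $k\ge1$, level $M$, and character $\chi$. We call $f$ an {\it eigenform} if it is an eigenfunction of $T_p$ for every prime $p\nmid M$. Let $m(z)$ be the order of vanishing of $f$ at a point $z$ of the upper half-plane $\HH$, let $e(z)$ be the order of the stabilizer of $z$ in $\Gamma_0(M)/\{\pm1\}$, and let $\psi(M)$ be the index of $\Gamma_0(M)$ in $\SL_2(\Z)$. The valence formula gives
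\begin{equation}\label{Z}
Z(f):=\sum_{z\in\Gamma_0(M)\backslash\HH}\frac{m(z)}{e(z)}=\Big(\frac{k}{12}-\nu(f)\Big)\psi(M),
\end{equation}
where $\nu(f)\ge0$ is the contribution of the cusps. This counts zeros with multiplicity. We write $Z_d(f)$ for the number of points of $\Gamma_0(M)\backslash\HH$ with $m(z)\ge1$, and $Z_s(f)$ for the number with $m(z)=1$. For eigenforms of fixed level one expects that
\begin{equation}\label{expected}
Z_s(f)\sim Z_d(f)\sim \frac{k}{12}\,\psi(M)\qquad (k\to\infty).
\end{equation}
In this paper we determine the order of magnitude of $Z_d(f)$ for every eigenform, and we prove \eqref{expected} for the forms with complex multiplication.

\smallskip

Three approaches to the zeros of eigenforms bear on their multiplicities, and we describe them for $M=1$. The first is to locate the zeros. Rankin and Swinnerton-Dyer \cite{RSD} did this for the Eisenstein series, whose zeros in the standard fundamental domain lie on the unit circle and are simple away from the elliptic points. No such description is known for cuspidal eigenforms.

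\smallskip

The second is equidistribution. By the work of Rudnick \cite{Ru} and Holowinsky and Soundararajan \cite{HS}, the zeros of cuspidal eigenforms equidistribute with respect to hyperbolic area. Hence the largest multiplicity is $o(k)$ and $Z_d(f)\to\infty$. The effective version of Lester, Matom\"aki, and Radziwi{\l}{\l} \cite{LMR} saves a small power of $\log k$.

\smallskip

The third, due to Ghosh and Sarnak \cite{GS}, is to find sign changes of $f$ on the geodesics where it is real. They obtained $Z_d(f)\gg_\varepsilon k^{1/4-1/80-\varepsilon}$, and Matom\"aki \cite{Ma} improved this to
\[
Z_d(f)\gg_\varepsilon k^{1/4-\varepsilon}.
\]
This is the best published bound we know of that holds for every cuspidal eigenform. The zeros found in this way lie high in the cusp, in a region that contains only $k^{1/2+o(1)}$ zeros altogether. Our first result gives a positive proportion, uniformly in the level.

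\begin{theorem}\label{th1}
Let $p\nmid M$ be prime and let $f$ be an eigenfunction of $T_p$. Then
\[
Z_d(f)\ge \frac{(p-1)k-p^2(p+1)}{12p\,(p^2+2p-1)}\,\psi(M).
\]
In particular, every eigenform of odd level satisfies
\[
Z_d(f)\ge\frac{k-12}{168}\,\psi(M).
\]
\end{theorem}

Thus, for odd level, at least $1/14-o(1)$ of the zeros of each eigenform are distinct as $k\to\infty$. We also get a positive proportion when $k\ge13$ is fixed and the odd level grows. The number $12$ cannot be lowered, since the discriminant $\Delta$ has no zeros in $\HH$.

\smallskip

A proportion of distinct zeros below $1/2$ does not force any zero to be simple. To find simple zeros we use the Hecke relations at many primes together. By a {\it CM newform} we mean a newform attached to a Hecke character of an imaginary quadratic field; see \S\ref{secCM}.

\begin{theorem}\label{th2}
Fix $M$. As $k\to\infty$, uniformly over the CM newforms $f$ of weight $k$ and level $M$, we have
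\[
Z_s(f)=\Big(\frac{\psi(M)}{12}+o(1)\Big)k.
\]
\end{theorem}

The error term is not made explicit. Complex multiplication is used only in Proposition \ref{prop4}, an algebraic independence statement which we have not been able to prove for all eigenforms. In particular, we do not prove that every cuspidal eigenform has a positive proportion of simple zeros. We do show that large multiplicities are rare for every eigenform.

\begin{corollary}\label{cor1}
Let $f$ be an eigenform and let $X\ge16$. Then
\[
\sum_{\substack{z\in\Gamma_0(M)\backslash\HH\\ m(z)>X}} m(z)\ll_M \frac{k}{\log\log X}.
\]
\end{corollary}

Our proofs treat the Hecke relation as a vanishing sum in a function field. Bounding multiplicities in such a sum by a Wronskian is the method of Voloch \cite{Vo} and of Brownawell and Masser \cite{BM}. The additional difficulty here is that the terms may share many zeros, and we control this through the structure of isogeny graphs, for which see Kohel \cite{Ko}. For Theorem \ref{th2} we regard multiple zeros as common zeros of $f$ and $f'$ and bound these with an auxiliary polynomial. Related ideas appear in the work of Corvaja and Zannier \cite{CZ}, and in the symmetric differentials that Darondeau and Rousseau \cite{DR} attach to hyperplane arrangements.

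\section{Hecke translates and the proof of Theorem \ref{th1}}

We put $q=e^{2\pi iz}$, $F'=q\,dF/dq$, and $x^+=\max(x,0)$. For $F$ of weight $\kappa$ and $\alpha=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of positive determinant, we write $F|\alpha=(\det\alpha)^{\kappa/2}(cz+d)^{-\kappa}F(\alpha z)$.

\smallskip

Let $w$ be a function on $\HH$ that is invariant under a subgroup $G$ of finite index in $\SL_2(\Z)$ and is supported on finitely many orbits. Its mean is
\[
\langle w\rangle=\frac{\pi/3}{\operatorname{area}(G\backslash\HH)}\sum_{z\in G\backslash\HH}\frac{w(z)}{e_G(z)},
\]
where $e_G(z)$ is the order of the stabilizer of $z$ in the image of $G$ in $\mathrm{PSL}_2(\Z)$. This does not depend on $G$. Since $\alpha\in\mathrm{GL}_2^+(\mathbb Q)$ acts by an isometry, we have
\begin{equation}\label{invariance}
\langle w\circ\alpha\rangle=\langle w\rangle.
\end{equation}
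For a nonzero holomorphic modular form $F$ of weight $\kappa$ on $G$, let $\ord_\infty F$ be the least exponent of $q$ in its expansion, and let $\nu(F)$ be the average of $\ord_\infty(F|\gamma)$ over $\gamma\in G\backslash\SL_2(\Z)$. The valence formula then reads
\begin{equation}\label{valence}
\langle\ord_z F\rangle+\nu(F)=\frac{\kappa}{12}.
\end{equation}

\smallskip

Let $N$ be squarefree and coprime to $M$, and suppose that $f$ is an eigenfunction of $T_p$ for each $p\mid N$. Define
\[
r=\prod_{p\mid N}(p+1),\qquad t=\prod_{p\mid N}(p+2),\qquad t^*=\prod_{p\mid N}\Big(p+2-\frac1p\Big).
\]
Since $\sum_p p^{-2}<\frac12$, we have $t^*\ge t/2$. Theorem \ref{th1} and Corollary \ref{cor1} both come from the next inequality.

\begin{theorem}\label{th3}
With this notation,
\[
\big\langle (m-r+1)^+\big\rangle+\nu(f)\le\frac{r}{t^*}\cdot\frac{k+r-1}{12}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th1}]
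Take $N=p$. Since $\min(m,p)=m-(m-p)^+$, Theorem \ref{th3} and \eqref{valence} give
\[
\langle\min(m,p)\rangle\ge\frac{k}{12}-\frac{p(p+1)}{p^2+2p-1}\cdot\frac{k+p}{12}=\frac{(p-1)k-p^2(p+1)}{12(p^2+2p-1)}.
\]
The left-hand side is at most $p\,Z_d(f)/\psi(M)$.
\end{proof}

To prove Theorem \ref{th3}, we consider the matrices
\[
\A=\A_N=\Big\{\begin{pmatrix}a&b\\0&d\end{pmatrix}:\ a,d\ge1,\ ad\mid N,\ 0\le b<d\Big\}.
\]
These represent the integer matrices of positive determinant dividing $N$, modulo left multiplication by $\SL_2(\Z)$. Let $\B_p$ be the set of the $p+1$ elements of determinant $p$. For $\alpha\in\A$ with upper left entry $a_\alpha$, put
\[
g_\alpha=\chi(a_\alpha)\,f|\alpha,
\]
and let $V$ be the span of these {\it translates}. Note that $\ord_z g_\alpha=m(\alpha z)$.

\smallskip

Let $\U_p$ be the set of nonzero subspaces of $\mathbb F_p^2$, which consists of the plane and $p+1$ lines. Sending $\alpha$ to its row spaces modulo the primes $p\mid N$ identifies $\A$ with $\prod_{p\mid N}\U_p$, so $|\A|=t$. The eigenfunction property says that $\sum_{\beta\in\B_p}g_\beta=\lambda_pf$ for some constant $\lambda_p$. Applying $\chi(a_\alpha)|\alpha$ to this identity, where $p\nmid\det\alpha$, gives
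\begin{equation}\label{hecke}
\sum_{\alpha'}g_{\alpha'}=\lambda_p\,g_\alpha,
\end{equation}
where $\alpha'$ runs over the $p+1$ elements obtained from $\alpha$ by replacing its $p$-coordinate with a line.

\smallskip

We define {\it admissible} subsets of $\A$ recursively. If $N=1$, the one-point set $\A$ is admissible. Otherwise, let $p$ be the least prime factor of $N$. Delete one line from $\U_p$, and for each remaining $U\in\U_p$ choose an admissible subset $B_U$ of $\prod_{p'\mid N/p}\U_{p'}$. Then $\bigcup_U\{U\}\times B_U$ is admissible. Every admissible set has $r$ elements. We need two facts about these sets.

\begin{proposition}\label{prop1}
We have $\dim V=r$, and $\{g_\alpha:\alpha\in B\}$ is a basis of $V$ for every admissible $B$.
\end{proposition}

\begin{proposition}\label{prop2}
Let $w\ge0$ be $\Gamma_0(M)$-invariant and supported on finitely many orbits. Suppose that $F$ is a nonzero holomorphic modular form on $\Gamma(MN)$ such that
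\[
\ord_zF\ge\sum_{\alpha\in B}w(\alpha z)
\]
for every $z\in\HH$ and every admissible $B$. Then $\langle\ord_zF\rangle\ge t^*\langle w\rangle$.
\end{proposition}

If no two translates had a common zero, we could take $t$ in place of $t^*$ in our applications of Proposition \ref{prop2}. The proposition says that common zeros cost very little. It is proved in \S\ref{secprop2}.

\begin{proof}[Proof of Proposition \ref{prop1}]
Let $B$ be admissible. By induction, $\{U\}\times B_U$ spans the translates with $p$-coordinate $U$, for each $U$ other than the deleted line. By \eqref{hecke}, these span the remaining translates. Hence $B$ spans $V$, and it suffices to show that $\dim V\ge r$.

\smallskip

Let $\gamma\in\Gamma_1(M)$ and write $\alpha\gamma=\gamma'\beta$ with $\gamma'\in\SL_2(\Z)$ and $\beta\in\A$. Reducing modulo $M$ shows that $\gamma'\in\Gamma_0(M)$, with upper left entry congruent to $a_\alpha/a_\beta$. Hence $g_\alpha|\gamma=g_\beta$. Since $\Gamma_1(M)$ maps onto $\SL_2(\Z/N\Z)$, the latter group acts on $V$, and it permutes the translates as it permutes $\prod_p\U_p$.

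\smallskip

The group $\SL_2(\mathbb F_p)$ is doubly transitive on lines. Therefore the formal linear combinations of lines with coefficient sum zero form an irreducible representation $\mathrm{St}_p$ of dimension $p$. For $h\mid N$, the representations $\mathrm{St}_h=\bigotimes_{p\mid h}\mathrm{St}_p$ of $\SL_2(\Z/N\Z)$ are irreducible and pairwise non-isomorphic. The translates of determinant $h$ give an equivariant map $\mathrm{St}_h\to V$. Let $L_p$ be the line spanned by $(0,1)$. By \eqref{hecke}, the image of
\[
\bigotimes_{p\mid h}\Big([L_p]-\frac1{p+1}\sum_L[L]\Big)
\]
is a linear combination of the functions $f(h'z)$ with $h'\mid h$, in which $f(hz)$ has a nonzero coefficient. These functions are linearly independent, because the least positive exponents in their expansions are different. So each $\mathrm{St}_h$ embeds in $V$, and $\dim V\ge\sum_{h\mid N}h=r$.
\end{proof}

\section{Proof of Proposition \ref{prop2}}\label{secprop2}

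We first orient the $p$-isogeny graph so that nearly all the edges at each vertex point outwards.

\begin{lemma}\label{lemma1}
There is a function $\omega:\HH\times\HH\to[0,1]$, invariant under $\SL_2(\Z)$ in each variable, such that
\[
\omega(z,z')+\omega(z',z)=1\qquad\text{and}\qquad\sum_{\beta\in\B_p}\omega(z,\beta z)\ge p.
\]
\end{lemma}

\begin{proof}
Identify $\SL_2(\Z)\backslash\HH$ with the set of lattices $\Lambda\subset\mathbb C$ up to scaling. If $z$ corresponds to $\Lambda$, then the points $\beta z$ correspond to the $p+1$ sublattices $\Lambda'$ of index $p$. We shall define a height $\eta(\Lambda)$. We take $\omega(\Lambda,\Lambda')$ to be $1$, $\frac12$, or $0$ according as $\eta(\Lambda')$ is greater than, equal to, or less than $\eta(\Lambda)$.

\smallskip

In each isogeny class without complex multiplication, fix a lattice $\Lambda_0$. Any $\Lambda$ in the class has exactly one rescaling that is contained in $\Lambda_0$ but in no $\ell\Lambda_0$ with $\ell$ prime. Rescale it in this way and put $\eta(\Lambda)=[\Lambda_0:\Lambda]$. If $\Lambda'\subset\ell\Lambda_0$, then $p\Lambda\subset\ell\Lambda_0$, which forces $\ell=p$ and $\Lambda'=\Lambda\cap p\Lambda_0$. So at least $p$ of the sublattices have $\eta(\Lambda')=p\,\eta(\Lambda)$.

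\smallskip

If $\operatorname{End}\Lambda=\Z[\tau]$ is a quadratic order, let $\eta(\Lambda)$ be its conductor. From $p\Lambda\subset\Lambda'\subset\Lambda$ we get $\eta(\Lambda')/\eta(\Lambda)\in\{1/p,1,p\}$. If the ratio is not $p$, then $\tau\Lambda'\subset\Lambda'$, so $\Lambda'/p\Lambda$ is an eigenline of $\tau$ on $\Lambda/p\Lambda$. Now $\tau$ does not act as a scalar $a$ there, since $(\tau-a)/p\notin\Z[\tau]$. If $p\mid\eta(\Lambda)$, the characteristic polynomial of $\tau$ has a double root modulo $p$, so there is only one eigenline. If $p\nmid\eta(\Lambda)$, there are at most two eigenlines, and each gives the ratio $1$. In both cases the sum in the lemma is at least $p$.
\end{proof}

For $w$ as in Proposition \ref{prop2} and $p\nmid M$, define
\[
R_pw(z)=w(z)+\sum_{\beta\in\B_p}w(\beta z)-\min_{\beta\in\B_p}w(\beta z).
\]
Right multiplication by $\Gamma_0(M)$ permutes the cosets $\Gamma_0(M)\beta$. Hence $R_pw$ is again nonnegative, $\Gamma_0(M)$-invariant, and supported on finitely many orbits.

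\begin{lemma}\label{lemma2}
We have $\langle R_pw\rangle\ge(p+2-1/p)\langle w\rangle$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma1} and \eqref{invariance},
\begin{equation}\label{transport}
p\,\big\langle\min_\beta w(\beta z)\big\rangle\le\sum_{\beta\in\B_p}\big\langle\omega(z,\beta z)\,w(\beta z)\big\rangle=\sum_{\beta\in\B_p}\big\langle\omega(\beta^{-1}z,z)\,w(z)\big\rangle.
\end{equation}
In each term on the right, replace $z$ by $\gamma z$ and average over $\gamma\in\Gamma(Mp)\backslash\Gamma_0(M)$. The integer matrix $p\beta^{-1}\gamma$ has determinant $p$. It falls equally often into each coset $\SL_2(\Z)\beta'$ with $\beta'\in\B_p$, since $\Gamma_0(M)$ is transitive on the lines in $\mathbb F_p^2$. Each term therefore equals
\[
\frac1{p+1}\Big\langle w(z)\sum_{\beta'\in\B_p}\omega(\beta'z,z)\Big\rangle.
\]
The inner sum is at most $(p+1)-p=1$. So \eqref{transport} is at most $\langle w\rangle$, and the lemma follows from \eqref{invariance}.
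\end{proof}

\begin{proof}[Proof of Proposition \ref{prop2}]
Let $p_1<\dots<p_s$ be the prime factors of $N$. We claim that for each $z$ there is an admissible $B$ with
\[
\sum_{\alpha\in B}w(\alpha z)=R_{p_1}\cdots R_{p_s}w(z).
\]
Put $w_1=R_{p_2}\cdots R_{p_s}w$. Then $R_{p_1}w_1(z)$ is the sum of $w_1(\beta z)$ over all $\beta\in\A_{p_1}$ except one element of $\B_{p_1}$. By induction, $w_1(\beta z)=\sum_{\alpha'\in B_\beta}w(\alpha'\beta z)$ for some admissible $B_\beta\subset\A_{N/p_1}$. Up to an integer translation on the left, $\alpha'\beta$ belongs to $\A_N$. Its $p_1$-coordinate is that of $\beta$, and its other coordinates are those of $\alpha'$ multiplied by $\beta$. At these other primes, multiplication by $\beta$ fixes the plane and permutes the lines. So the products $\alpha'\beta$ form an admissible set, which proves the claim.

\smallskip

It follows that $\ord_zF\ge R_{p_1}\cdots R_{p_s}w(z)$ for all $z$. We take means and apply Lemma \ref{lemma2} once for each prime.
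\end{proof}

\section{Proofs of Theorem \ref{th3} and Corollary \ref{cor1}}

\begin{proof}[Proof of Theorem \ref{th3}]
Let $W=\det\big(g_j^{(i)}\big)_{0\le i<r,\,1\le j\le r}$ be the Wronskian of a basis $g_1,\dots,g_r$ of $V$. It is not identically zero, and a change of basis multiplies it by a nonzero constant. Give $W$ the weight $r(k+r-1)$. By the product and chain rules, $W|\gamma$ is the Wronskian of $g_1|\gamma,\dots,g_r|\gamma$ for every $\gamma\in\SL_2(\Z)$. Hence $W$ is a holomorphic modular form on $\Gamma(MN)$.

\smallskip

By Proposition \ref{prop1}, we may compute $W$ from any admissible set. Every entry in the column of $g_\alpha$ vanishes at $z$ to order at least $(m(\alpha z)-r+1)^+$. Proposition \ref{prop2} therefore gives
\begin{equation}\label{interior}
\langle\ord_zW\rangle\ge t^*\big\langle(m-r+1)^+\big\rangle.
\end{equation}

\smallskip

We turn to the cusps. Let $B_0$ be the set of $\beta=\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)\in\A$ having no coordinate equal to the line spanned by $(1,0)$. At a prime $p\mid N$, the plane corresponds to $p\nmid ad$, the line $L_p$ corresponds to $p\mid a$, and the other $p-1$ permitted lines correspond to $p\mid d$. Thus
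\[
\sum_{\beta\in B_0}\frac ad=\prod_{p\mid N}\Big(1+p+\frac{p-1}{p}\Big)=t^*.
\]
Fix $\gamma\in\SL_2(\Z)$. For each $\beta\in B_0$ there are unique $\alpha\in\A$ and $\gamma_\beta\in\SL_2(\Z)$ with $\alpha\gamma=\gamma_\beta\beta$. These $\alpha$ form a product set that omits one line at each prime, and such a set is admissible. Hence
\[
\ord_\infty(W|\gamma)\ge\sum_{\beta\in B_0}\ord_\infty(f|\gamma_\beta\beta)=\sum_{\beta\in B_0}\frac ad\,\ord_\infty(f|\gamma_\beta).
\]
The cosets $\Gamma_0(M)\gamma$ are indexed by the bottom rows $x(\gamma)\in\mathbb P^1(\Z/M\Z)$, and $x(\gamma_\beta)=x(\gamma)\beta^{-1}$. So, for fixed $\beta$, the map $\gamma\mapsto\gamma_\beta$ permutes these cosets. Averaging over $\gamma$, we obtain
\begin{equation}\label{cusps}
\nu(W)\ge t^*\nu(f).
\end{equation}
The theorem follows on adding \eqref{interior} and \eqref{cusps} and applying \eqref{valence} to $W$.
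\end{proof}

{\sc Remark}. Equality holds in Theorem \ref{th3} for $f=\Delta$ and $N=2$, when both sides are $1$.

\begin{proof}[Proof of Corollary \ref{cor1}]
By \eqref{Z}, the sum is empty unless $X\ll_Mk$, so we assume this. Let $N$ be the product of the primes $p\le\frac14\log X$ that do not divide $M$. Since $\prod_{p\le y}p\le4^y$, we have $r\le N^2\le X^{\log2}\le X/2$. By Mertens' theorem,
\[
\frac r{t^*}\le2\prod_{p\mid N}\frac{p+1}{p+2}\ll_M\frac1{\log\log X}.
\]
If $m(z)>X$, then $m(z)\le2(m(z)-r+1)$. Since $e(z)\le3$, the result follows from Theorem \ref{th3}.
\end{proof}

\section{Proof of Theorem \ref{th2}}

The Wronskian uses $r-1$ derivatives, so it is blind to zeros of multiplicity less than $r$. We now replace it by an expression involving only first derivatives. The following proposition supplies one of small degree.

\begin{proposition}\label{prop3}
Let $S$ be a polynomial ring over $\mathbb C$ in $R$ variables. Let $J_1,\dots,J_t$ be ideals of $S$, each generated by two linearly independent linear forms, and suppose that $t\ge R$. Then $J_1\cap\dots\cap J_t$ contains a nonzero homogeneous polynomial of degree at most $6\sqrt{tR}$.
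\end{proposition}

A direct count of linear conditions gives a degree of order $R\sqrt t$. That would be of no use to us, since in our application $t/R$ is at most of order $\log\log R$. The inequality \eqref{harris} below, which resembles the correlation inequality of Harris \cite{Ha}, takes account of the overlap between the conditions.

\begin{proof}
For a graded vector space $I=\bigoplus_D I_D$ and $0<u<1$, put $H_I(u)=\sum_D(\dim I_D)u^D$. We first show that, if $I$ is a homogeneous ideal and $J$ is one of the $J_i$, then
\begin{equation}\label{harris}
H_{I\cap J}(u)\ge\big(1-(1-u)^2\big)H_I(u).
\end{equation}
Choose coordinates so that $J=(x_1,x_2)$. Let $\bar I\cong I/(I\cap J)$ be the image of $I$ in $S/J$, and lift a homogeneous basis of $\bar I$ to homogeneous polynomials $P_l\in I$. The polynomials $x_1^ix_2^jP_l\in I$ are linearly independent. Indeed, if $s$ is the least value of $i+j$ occurring in a relation, then we obtain a contradiction in $J^s/J^{s+1}$, which is free over $S/J$ on the monomials $x_1^ix_2^{s-i}$. Hence $H_I(u)\ge(1-u)^{-2}H_{\bar I}(u)$. As $H_{I\cap J}=H_I-H_{\bar I}$, this proves \eqref{harris}.

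\smallskip

Now let $I=J_1\cap\dots\cap J_t$, and let $D$ be the least degree with $I_D\ne0$. For $u<v<1$, repeated use of \eqref{harris} gives
\[
\big(1-(1-u)^2\big)^t(1-u)^{-R}\le H_I(u)\le(u/v)^DH_S(v)=(u/v)^D(1-v)^{-R}.
\]
Take $u=1-2\delta$ and $v=1-\delta$, where $\delta=\frac14\sqrt{R/t}\le\frac14$. Then $u/v\le e^{-\delta}$ and $1-4\delta^2\ge e^{-5\delta^2}$. Therefore $\delta D\le5t\delta^2+R\log2$, and so $D\le6\sqrt{tR}$.
\end{proof}

We must also know that the auxiliary polynomial does not vanish identically on the translates. This is proved in \S\ref{secCM}.

\begin{proposition}\label{prop4}
Fix $M$, a squarefree $N$ coprime to $M$, and $D_0\ge1$. Let $f$ be a CM newform of level $M$ and weight $k\ge k_0(M,N,D_0)$, and let $g_1,\dots,g_r$ be a basis of $V$. Then no nonzero polynomial over $\mathbb C$ of degree at most $D_0$ vanishes identically at $(g_1,\dots,g_r,g_1',\dots,g_r')$.
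\end{proposition}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $0<\varepsilon<\frac12$. Since $\sum_p1/p$ diverges, we can fix $N$ with $r\le\varepsilon^2t$. Let $S$ be the symmetric algebra of $V\oplus V$, a polynomial ring in $R=2r$ variables. For $g\in V$, write $x(g)$ and $y(g)$ for the two copies of $g$ in $S$, and put
\[
I=\bigcap_{\alpha\in\A}\big(x(g_\alpha),\,y(g_\alpha)\big).
\]
By Proposition \ref{prop3}, $I$ contains a nonzero homogeneous polynomial $P$ of degree $D\le6\sqrt{2rt}\le9\varepsilon t$.

\smallskip

The ideal $I$ is homogeneous in $x$ and in $y$ separately, so we may suppose that $P$ is too. It is also stable under the derivation of $S$ that sends $y(g)$ to $x(g)$ and $x(g)$ to $0$. Apply this derivation to $P$ as often as possible without reaching zero. We may then suppose in addition that
\begin{equation}\label{shear}
P(x,y+ux)=P(x,y)\qquad\text{for every scalar }u.
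\end{equation}

\smallskip

Let $\Phi$ be the function obtained from $P$ by substituting $g$ for $x(g)$ and $g'$ for $y(g)$. By Proposition \ref{prop4}, $\Phi$ is not identically zero once $k$ is large in terms of $M$ and $\varepsilon$. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\Z)$, we have
\[
(cz+d)^{-k-2}g'(\gamma z)=(g|\gamma)'+\frac{kc}{2\pi i(cz+d)}\,g|\gamma.
\]
Give $\Phi$ the weight $Dk+2\deg_yP\le D(k+2)$. By \eqref{shear}, $\Phi|\gamma$ is obtained from $P$ by substituting $g|\gamma$ and $(g|\gamma)'$. Hence $\Phi$ is a holomorphic modular form on $\Gamma(MN)$.

\smallskip

Let $B$ be admissible. By Proposition \ref{prop1}, the elements $x(g_\alpha)$ and $y(g_\alpha)$ with $\alpha\in B$ may be taken as the variables of $S$. Since $P\in I$, each monomial of $P$ in these variables contains $x(g_\alpha)$ or $y(g_\alpha)$ for every $\alpha\in B$. Therefore
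\[
\ord_z\Phi\ge\sum_{\alpha\in B}\big(m(\alpha z)-1\big)^+.
\]
Proposition \ref{prop2} and \eqref{valence} now give
\[
\big\langle(m-1)^+\big\rangle\le\frac{D(k+2)}{12\,t^*}\le\frac32\,\varepsilon\,(k+2).
\]
Also, $\nu(f)\le\varepsilon^2(k+r)/6$ by Theorem \ref{th3}. The quantity $m-2(m-1)^+$ equals $1$ when $m=1$ and is at most $0$ otherwise. Hence
\[
\frac{Z_s(f)}{\psi(M)}\ge\frac k{12}-\nu(f)-2\big\langle(m-1)^+\big\rangle\ge\Big(\frac1{12}-4\varepsilon\Big)k
\]
for all large $k$. In the other direction, \eqref{Z} gives $Z_s(f)\le k\psi(M)/12+O_M(1)$. Since $\varepsilon$ is arbitrary, the theorem follows.
\end{proof}

\section{Proof of Proposition \ref{prop4}}\label{secCM}

A CM newform of weight $k\ge2$ and level $M$ has the shape
\[
f=\sum_{(\mathfrak a,\mathfrak m)=1}\xi(\mathfrak a)\,q^{\mathrm N\mathfrak a};
\]
see \cite[\S3]{Ri}. Here $\mathfrak a$ runs over the nonzero integral ideals of an imaginary quadratic field $K$, and $\xi$ is a Hecke character of conductor $\mathfrak m$ with $\xi((\mu))=\mu^{k-1}$ for $\mu\equiv1\pmod{\mathfrak m}$. The level is $M=|\operatorname{disc}K|\,\mathrm N\mathfrak m$. There are finitely many choices of $K$ and $\mathfrak m$, so we may fix them.

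\smallskip

We first replace the values of $\xi$ by indeterminates $X_{\mathfrak p}$, one for each prime ideal $\mathfrak p\nmid\mathfrak m$. Define $X_{\mathfrak a}$ by complete multiplicativity, put $A(n)=\sum_{\mathrm N\mathfrak a=n}X_{\mathfrak a}$, and let $E$ be the field generated over $\mathbb Q$ by the $X_{\mathfrak p}$. For each triple $\iota=(a,d,c)$ with $ad\mid N$ and $c\in(\Z/d\Z)^\times$, let
\[
F_\iota=\sum_{n\equiv c\ (\mathrm{mod}\ d)}A(n)\,q^{an/d}\in E[[q^{1/N}]].
\]
The number of triples is $\prod_{p\mid N}(1+1+(p-1))=r$.

\begin{lemma}\label{lemma3}
The $2r$ series $F_\iota$ and $F_\iota'$ are algebraically independent over $E$.
\end{lemma}

\begin{proof}
Suppose not. Let $P\in E[x_\iota,y_\iota]$ be a nonzero polynomial of least total degree with $P(F,F')=0$. Among the triples for which $x_\iota$ or $y_\iota$ occurs in $P$, choose $\iota=(a,d,c)$ with $\rho=a/d$ minimal. Let $G_1$ and $G_2$ be the values of $\partial P/\partial x_\iota$ and $\partial P/\partial y_\iota$ at $(F,F')$. By the minimality of the degree, they are not both zero.

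\smallskip

Since $d$ is coprime to the discriminant of $K$, infinitely many primes $\ell\equiv c\pmod d$ split in $K$. Let $\mathfrak l$ be a prime above such an $\ell$. If $\ell$ is large, then $\mathfrak l\nmid\mathfrak m$ and $X_{\mathfrak l}$ does not occur in the coefficients of $P$. Apply $\partial=\partial/\partial X_{\mathfrak l}$ to each coefficient of the identity $P(F,F')=0$. We have $\partial A(\ell)=1$, and $\partial A(n)=0$ unless $\ell\mid n$. Thus
\[
\partial F_\iota=q^{\rho\ell}+O(q^{2\rho\ell})\qquad\text{and}\qquad\partial F'_\iota=\rho\ell\,q^{\rho\ell}+O(q^{2\rho\ell}).
\]
The triples $(a,d,c')$ with $c'\ne c$ contribute $O(q^{2\rho\ell})$. Because $N$ is squarefree, the ratio $a/d$ determines $a$ and $d$. So every other triple occurring in $P$ has a ratio $\rho'>\rho$, and contributes $O(q^{\rho'\ell})$. Dividing by $q^{\rho\ell}$, we find that
\[
G_1+\rho\ell\,G_2=O(q^{\sigma\ell})
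\]
for some $\sigma>0$ independent of $\ell$. Each fixed coefficient of the left-hand side therefore vanishes for infinitely many $\ell$. This forces $G_1=G_2=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop4}]
Form the matrix whose rows list the $q$-coefficients of the monomials of degree at most $D_0$ in the $F_\iota$ and $F_\iota'$. By Lemma \ref{lemma3}, it has a nonzero maximal minor
\[
Q=\sum_{\mathfrak a}c_{\mathfrak a}X_{\mathfrak a},
\]
a polynomial with rational coefficients that does not depend on $k$ or $\xi$. Under the substitution $X_{\mathfrak p}=\xi(\mathfrak p)$, the series $F_\iota$ becomes
\[
\frac1d\sum_{b\bmod d}e^{-2\pi ibc/d}f\Big(\frac{az+b}{d}\Big)\in V.
\]
If $Q(\xi)\ne0$, the specialized monomials are linearly independent over $\mathbb C$. In particular, these $r$ functions form a basis of $V$. The conclusion of the proposition holds for this basis, and hence for every basis. It remains to show that $Q(\xi)\ne0$ when $k$ is large.

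\smallskip

Every unit of $K$ has order dividing $12$, so there is a Hecke character $\phi$ of conductor $1$ with $\phi((\mu))=\mu^{12}$. Write $\xi=\xi_0\phi^j$ with $j=\lfloor k/12\rfloor$. The character $\xi_0$ is defined modulo $\mathfrak m$ and has one of twelve infinity types, so it lies in a finite set. For each choice of $\xi_0$,
\begin{equation}\label{powersum}
Q(\xi)=\sum_{\mathfrak a}c_{\mathfrak a}\,\xi_0(\mathfrak a)\,\phi(\mathfrak a)^j.
\end{equation}
Suppose that $\phi(\mathfrak a)/\phi(\mathfrak b)$ is a root of unity, and write $(\mathfrak a\mathfrak b^{-1})^{h}=(\mu)$, where $h$ is the class number of $K$. Then $\mu^{12}$ is a root of unity, so $\mathfrak a=\mathfrak b$.

\smallskip

By the Skolem--Mahler--Lech theorem \cite{Le}, a nonempty finite sum $\sum_ib_i\theta_i^{\,j}$ with $b_i,\theta_i\in\mathbb C^\times$ vanishes for only finitely many integers $j\ge0$, provided that no ratio $\theta_i/\theta_{i'}$ with $i\ne i'$ is a root of unity. This applies to \eqref{powersum} and completes the proof.
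\end{proof}

\end{document}
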